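\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{oss}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\bar H}
\newcommand{\vp}{\varphi}

\begin{document}

\title[The Eyring--Kramers law without reversibility]{Beyond large deviations for fast stochastic volatility models: the Eyring--Kramers law without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

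\begin{abstract}
We consider small-noise diffusions whose drift and volatility are fully coupled to a faster process. We prove the Eyring--Kramers law for the time of escape over a saddle, with a complete asymptotic expansion, when the optimal path is unique and nondegenerate. We assume no reversibility, no knowledge of the invariant measure, and no smoothness of the quasipotential at the saddle. In the absence of a fast variable this proves the formula of Bouchet and Reygner for irreversible diffusions, in a form that remains valid when the quasipotential is singular. A fast variable adds to the prefactor a geometric term, which we compute from the cell problem.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the rare events of the two-scale system
\begin{equation}\label{sys}
\begin{cases}
dX_t=f(X_t,Y_t)\,dt+\sqrt{2\eps}\,\sigma(X_t,Y_t)\,dW_t, & X_0=x\in\R^n,\\
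dY_t=\frac{\eps}{\delta}\,b(X_t,Y_t)\,dt+\sqrt{\frac{2\eps}{\delta}}\,\tau(X_t,Y_t)\,dW_t, & Y_0=y\in\R^m,
\end{cases}
\end{equation}
where $\delta=\eps^\alpha$, the coefficients are periodic in $y$, and the noise is nondegenerate. Bardi, Cesaroni and Ghilli \cite{BCG} studied \eqref{sys} with a slow drift of order $\eps$ and with $b,\tau$ independent of $x$. They found an effective Hamiltonian $\bH$ and a large deviation principle in each of the regimes $\alpha>2$ (supercritical), $\alpha=2$ (critical) and $\alpha<2$ (subcritical). For a drift of order one see \cite{V,FK,Sp,P}. All these results describe a rare event only up to a factor $e^{o(1/\eps)}$. Our purpose is to determine this factor for the basic rare event of small-noise theory, the escape from a stable state.

Suppose that the averaged drift has a sink $\bar x$, and that the cheapest way out of its basin crosses a saddle $x_*$ with unstable eigenvalue $\lambda_+$. Suppose also that the optimal path $\gamma$, called the \emph{instanton}, is unique and nondegenerate. Our main result, Theorem \ref{main}, states that for $\alpha\ge2$ the escape time $T$ is asymptotically exponential and
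\[
\frac1{E[T]}\sim e^{-S(\nu)/\eps}\big(C_0(\nu)+\eps C_1(\nu)+\eps^2C_2(\nu)+\cdots\big),\qquad \nu=\eps^{\frac\alpha2-1},
\]
with smooth functions $S$ and $C_k$. Let $V$ be the quasipotential of $\bH$. If $D^2V$ has an invertible limit $Z_*$ along $\gamma$, the leading coefficient is
\begin{equation}\label{EK}
C_0=\frac{\lambda_+}{2\pi}\sqrt{\frac{\det D^2V(\bar x)}{|\det Z_*|}}\;\exp\Big(-\int_{-\infty}^{+\infty}\Theta(\gamma(t))\,dt\Big),
\end{equation}
where $\Theta=\tr\bH_{xp}+\frac12\tr(\bH_{pp}D^2V)-\beta$. The term $\beta$ is computed from the eigenfunctions of the cell problem. In general $V$ is singular at the saddle, and then \eqref{EK} is replaced by a limit along $\gamma$, which we prove always exists.

In the supercritical regime the Taylor expansion of $S$ reveals thresholds that large deviations cannot see: a further term may enter the exponent at each value $\alpha=2+2/j$. Replacing \eqref{sys} by the averaged diffusion gives the correct mean escape time for $\alpha>4$, and for $\alpha>3$ if the slow and fast noises are uncorrelated. Below these values the error can be exponentially large. We do not treat the subcritical regime, where $\bH$ need not be smooth.

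\smallskip
The result is of interest already when there is no fast variable. The exponential order of $T$ is then given by the theory of Freidlin and Wentzell \cite{FW}. The prefactor, which goes back to Eyring and Kramers, was established for reversible diffusions in \cite{BEGK,HKN}. It was extended to irreversible diffusions that preserve a given Gibbs measure in \cite{LMS,LM,LS,BLM}. A general irreversible diffusion has no such structure. For this case Maier and Stein \cite{MS} gave a formal analysis in the plane, and Bouchet and Reygner \cite{BR} derived \eqref{EK}, with $\beta=0$, formally and for smooth $V$. The closest rigorous results we know concern the invariant density where $V$ is smooth \cite{Sh,Day}, and the exit through a noncharacteristic boundary \cite{Day,LMN}. To our knowledge, the passage over a saddle had not been proved without a Gibbs structure. For two-scale systems the exponent is discussed in \cite{BGTV}, and formal prefactors for a fast jump process appear in \cite{NK}. The term $\beta$ is akin to the geometric phase of \cite{SN}.

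The proof avoids the singularities of $V$ by cutting the instanton in two. On the first part we expand the quasi-stationary density, whose phase is smooth near the sink. On the second part we expand the probability of crossing, whose phase is smooth near the saddle. The escape rate is a flux between these two functions, and it can be computed on the overlap. We borrow perturbed test functions from \cite{E}, the smoothing of subsolutions from \cite{FS}, expansions to all orders from \cite{HS}, and the error function ansatz at the saddle from \cite{BEGK,LM,BLM}.

Section \ref{s2} sets up the problem. Sections \ref{s3} and \ref{s4} study the effective Hamiltonian and its quasipotential. In Section \ref{s5} we construct two approximate solutions, and in Section \ref{s6} we compare the first one with the true density. Section \ref{s7} contains the Eyring--Kramers law and Section \ref{s8} its applications. Some standard tools are collected in the Appendix.

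\section{The fast stochastic volatility problem}\label{s2}
\subsection{The stochastic model}
Let $n\ge1$, $m\ge0$, $\alpha\ge2$ and $\T=\R^m/\mathbb Z^m$. If $m=0$, then $\T$ is a point and we take $\alpha=2$. The coefficients $f,\sigma,b,\tau$ are $C^\infty$ on $\R^n\times\T$ and bounded with all their derivatives. For some $\theta>0$ they satisfy
\begin{equation}\label{ell}
|\sigma^T\xi+\tau^T\eta|^2\ge\theta(|\xi|^2+|\eta|^2)\qquad\forall\,\xi\in\R^n,\ \eta\in\R^m.
\end{equation}
Put $\nu=\eps^{\alpha/2-1}$ and $\nu_0=\lim_{\eps\to0}\nu\in\{0,1\}$. The generator of \eqref{sys} is
\[
\cL=\eps\tr(\sigma\sigma^TD^2_{xx})+f\cdot D_x+\frac2\nu\sum_{i,j}(\sigma\tau^T)_{ij}\partial_{x_i}\partial_{y_j}+\frac1{\nu^2\eps}\cB_x,
\]
where $\cB_x=\tr(\tau\tau^TD^2_{yy})+b\cdot D_y$. Let $\mu_x$ be the invariant probability measure of $\cB_x$. The averaged drift is $F(x)=\int_\T f(x,y)\,d\mu_x(y)$.

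Throughout, $\eps$ is small and $c,C>0$ are independent of $\eps$. \emph{Smooth} means $C^\infty$ in all variables, including $\nu$ up to $\nu=0$. A quantity is $O(\eps^\infty)$ if it is $O(\eps^k)$ for all $k$. It is \emph{polynomially bounded} if it is $O(\eps^{-k})$ for some $k$; this is the case of $1/\nu$.

\subsection{The exit problem}
Let $D\subset\R^n$ be a bounded smooth domain, and let $T$ be the exit time of $X_t$ from $D$. We assume the following.

\begin{itemize}
\item[(A1)] $F$ has exactly two zeros in $\bar D$, namely $\bar x,x_*\in D$. The matrix $DF(x_*)$ has a simple eigenvalue $\lambda_+>0$. Its other eigenvalues, and all those of $DF(\bar x)$, have negative real part. One branch of the unstable curve of $x_*$ stays in $D$ and tends to $\bar x$, and the other leaves $\bar D$. There is a smooth function $G_0$ with $F\cdot DG_0\le-|F|^2$ in $\bar D$.
\end{itemize}

The last condition excludes further recurrence. In a bistable system, $D$ is typically a large ball minus a small ball around the second stable state. We denote by $\Omega$ the open set of points whose trajectory under $F$ stays in $D$ and tends to $\bar x$.

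Let $\lambda_\eps>0$ be the principal Dirichlet eigenvalue of $-\cL$ in $D\times\T$. The \emph{quasi-stationary density} $\rho>0$ is defined by $\cL^*\rho=-\lambda_\eps\rho$, $\rho=0$ on $\partial D\times\T$, and $\int\rho=1$. For smooth $g$, Green's formula gives
\begin{equation}\label{green}
\int\rho\,(\cL+\lambda_\eps)g=0\ \text{ if } g=0\text{ on }\partial D\times\T,\qquad \int\rho\,(\cL+\lambda_\eps)g\ge0\ \text{ if }g\ge0.
\end{equation}

\subsection{The log-transform}
For a smooth function $\psi(x)$ we have
\begin{equation}\label{conj}
e^{-\psi/\eps}\cL\big(e^{\psi/\eps}u\big)=\big(\eps^{-1}\cA+\cM_\psi+\eps\cN\big)u,
\end{equation}
where the following operators are evaluated at $p=D\psi(x)$:
\begin{gather*}
\cA=\nu^{-2}\cB_x+2\nu^{-1}(\tau\sigma^Tp)\cdot D_y+h,\qquad h=|\sigma^Tp|^2+f\cdot p,\\
\cM_\psi=\cA_p\cdot D_x+\tr(\sigma\sigma^TD^2\psi),\qquad \cN=\tr(\sigma\sigma^TD^2_{xx}).
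\end{gather*}
Here $\cA_p=f+2\sigma\sigma^Tp+2\nu^{-1}\sigma\tau^TD_y$ is the derivative of $\cA$ in $p$. Taking adjoints in \eqref{conj} gives the corresponding formula for $e^{\psi/\eps}\cL^*e^{-\psi/\eps}$.

\section{The effective Hamiltonian}\label{s3}
\subsection{The cell problem}
We define $\bH=\bH_\nu(x,p)$ as the principal eigenvalue of $\cA$ on $\T$:
\[
\cA\vp=\bH\vp,\qquad \cA^*\vp^*=\bH\vp^*,\qquad \vp,\vp^*>0,\qquad \langle1,\vp\rangle=\langle\vp^*,\vp\rangle=1.
\]
The brackets denote the product of $L^2(\T)$. For $\nu=1$, $\log\vp$ is the corrector of the critical cell problem of \cite{BCG}.

\begin{prop}\label{cell}
(a) The functions $\bH$, $\vp^*$ and $w:=(\vp-1)/\nu^2$ are smooth.

(b) At $p=0$ we have $\vp=1$, $\bH=0$ and $\bH_p=F$. Moreover $\bH_0=\int h\,d\mu_x$.

(c) $\bH_{pp}\ge2\theta I$ and $\bH\le C(1+|p|^2)$.

(d) If $g$ is smooth and $\langle\vp^*,g\rangle=0$, then $(\cA-\bH)u=g$ has a solution with $u/\nu^2$ smooth. If $\nu g$ is smooth and $\langle\vp,g\rangle=0$, then $(\cA^*-\bH)r=g$ has a solution with $r/\nu$ smooth.
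\end{prop}

\begin{proof}
The elliptic operators $\nu^2\cA$ form a smooth family, also at $\nu=0$, and their principal eigenvalue is simple. Hence $\vp$ and $\vp^*$ are smooth. Since $\cA1=h$,
\[
\bH=\langle\vp^*,h\rangle/\langle\vp^*,1\rangle .
\]
So $\bH$ is smooth, and (b) and the upper bound in (c) follow, because $\vp^*dy=\mu_x$ when $p=0$ or $\nu=0$. The Fredholm alternative for $\nu^2(\cA-\bH)$ gives (d), the solutions being normalised to have zero mean. Applying (d) to $(\cA-\bH)(\vp-1)=\bH-h$ completes the proof of (a).

Finally, for $\nu>0$,
\[
\nu^{-2}\cB_x\log\vp+|\sigma^Tp+\nu^{-1}\tau^TD_y\log\vp|^2+f\cdot p=\bH.
\]
Differentiate twice with respect to $p$ in a direction $\xi$, and integrate against $\vp\vp^*$, which is the invariant density of the linearised operator. We obtain
\[
\xi\cdot\bH_{pp}\xi=2\int_\T\big|\sigma^T\xi+\nu^{-1}\tau^TD_y(\xi\cdot D_p\log\vp)\big|^2\vp\vp^*\,dy\ge2\theta|\xi|^2
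\]
by \eqref{ell}. The case $\nu=0$ follows by continuity.
\end{proof}

\subsection{Transport operators and test functions}
Call a smooth function $u$ \emph{regular} if $\nu^{-2}D_yu$ is smooth. Then $\cM_\psi u$ is smooth. The function $\vp$ is regular, and so is the solution $u$ in (d). For smooth $r$, the functions $\nu\cM_\psi^*r$ and $\langle\vp,\cM^*_\psi r\rangle$ are smooth; for the latter, integrate by parts in $y$.

Let $\vp,\vp^*$ and $\bH$ be evaluated at $(x,D\psi(x))$, and put $\kappa_\psi=\langle\vp^*,\cM_\psi\vp\rangle$. Since $\bH_p=\langle\vp^*,\cA_p\vp\rangle$, every smooth $a(x)$ satisfies
\begin{equation}\label{transp}
\begin{aligned}
\langle\vp^*,\cM_\psi(a\vp)\rangle&=\bH_p\cdot Da+\kappa_\psi a,\\
\langle\vp,\cM^*_\psi(a\vp^*)\rangle&=-\operatorname{div}(a\bH_p)+\kappa_\psi a.
\end{aligned}
\end{equation}
Differentiating $(\cA-\bH)\vp=0$ twice in $p$ and pairing with $\vp^*$, we find
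\[
\kappa_\psi=\tfrac12\tr(\bH_{pp}D^2\psi)+\langle\vp^*,\cA_p\cdot\vp_x\rangle+(D^2\psi\,\bH_p)\cdot\langle\vp^*,\vp_p\rangle ,
\]
where $\vp_x,\vp_p$ are the partial derivatives of $\vp(y;x,p)$. Thus $\kappa_\psi=\frac12\tr(\bH_{pp}D^2\psi)$ at points where $F=0$ and $D\psi=0$. If $\bH(x,D\psi)\equiv0$, then $D^2\psi\,\bH_p=-\bH_x$, and
\begin{equation}\label{beta}
\kappa_\psi=\tfrac12\tr(\bH_{pp}D^2\psi)+\beta,\qquad \beta:=\langle\vp^*,\cA_p\cdot\vp_x\rangle-\bH_x\cdot\langle\vp^*,\vp_p\rangle .
\end{equation}
Note that $\beta=0$ if $p=0$, if $\nu=0$, or if $m=0$.

\begin{lem}\label{test}
Let $\psi$ be smooth on a compact set. There are positive functions $e_\psi$ and $e^*_\psi$, comparable to $e^{\psi/\eps}$ and $e^{-\psi/\eps}$ uniformly in $\eps$, such that
\begin{align*}
\cL e_\psi&=\big(\eps^{-1}\bH(x,D\psi)+\kappa_\psi+O(\eps)\big)e_\psi,\\
\cL^*e^*_\psi&=\big(\eps^{-1}\bH(x,D\psi)+O(1)\big)e^*_\psi .
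\end{align*}
\end{lem}

\begin{proof}
Take $e_\psi=e^{\psi/\eps}(\vp+\eps u)$ and $e_\psi^*=e^{-\psi/\eps}(\vp^*+\eps r)$, where by Proposition \ref{cell}(d)
\[
(\cA-\bH)u=\kappa_\psi\vp-\cM_\psi\vp,\qquad (\cA^*-\bH)r=\langle\vp,\cM_\psi^*\vp^*\rangle\vp^*-\cM_\psi^*\vp^*.
\]
Then use \eqref{conj}.
\end{proof}

\section{The quasipotential}\label{s4}
\subsection{The instanton}
In this section, objects without the subscript $\nu$ refer to $\nu=\nu_0$. Let $\bar L\ge0$ be the Legendre transform of $\bH$, and set
\[
V(x)=\inf\Big\{\int_0^t\bar L(\xi,\dot\xi)\,ds\ \Big|\ t>0,\ \xi(0)=\bar x,\ \xi(t)=x\Big\},\qquad S=V(x_*).
\]
The function $V$ is locally Lipschitz and $\bH(x,DV)\le0$ a.e.

An \emph{instanton} is a curve $\gamma:\R\to\R^n$ from $\bar x$ to $x_*$ with action $S$. It minimises the action on every interval, with free duration, so it lifts to a trajectory of the Hamiltonian flow in $\{\bH=0\}$. On this level $\theta|p|\le|F(x)|$. Hence the lift is a heteroclinic orbit from $(\bar x,0)$ to $(x_*,0)$.

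At these two points the linearised flow is
\[
\dot x=Jx+Qp,\qquad \dot p=-J^Tp,\qquad\text{with } J=DF,\ Q=\bH_{pp}>0.
\]
So they are hyperbolic. Their stable and unstable manifolds are smooth and Lagrangian, lie in $\{\bH=0\}$, and depend smoothly on $\nu$. Our remaining assumptions are the following.

\begin{itemize}
\item[(A2)] $V>S$ on $\partial\Omega\setminus\{x_*\}$.
\item[(A3)] There is exactly one instanton $\gamma$, up to time shifts. Along its lift, the tangent spaces of the unstable manifold of $(\bar x,0)$ and of the stable manifold of $(x_*,0)$ have a one-dimensional intersection.
\end{itemize}

\begin{oss}
The second part of (A3) is transversality within the energy level. Given (A1) and (A2), condition (A3) holds automatically if $n=1$, and also in the classical case $m=0$, $\sigma=I$, $f=-DG_0$.
\end{oss}

\subsection{The two phase functions}
\begin{prop}\label{saddle}
There are a small ellipsoid $B_*$ centred at $x_*$ and a smooth function $\zeta_\nu$ on it, for $\nu$ near $\nu_0$, such that $U_\nu:=\zeta_\nu^2/2$ has the following properties.

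(a) The graph of $-DU_\nu$ is the local stable manifold of $(x_*,0)$, so $\bH_\nu(x,-DU_\nu)=0$. Moreover $D\zeta_\nu\ne0$ and $\Omega\cap B_*=\{\zeta_\nu<0\}$.

(b) The field $E_*=\bH_{\nu,p}(x,-DU_\nu)$ has a hyperbolic sink at $x_*$, whose basin includes the forward invariant set $B_*$. Also $E_*\cdot D\zeta_\nu=(-\lambda_++O(|x-x_*|))\zeta_\nu$.

(c) $\kappa_{-U_\nu}\le-\lambda_+/2$ in $B_*$.
\end{prop}

\begin{proof}
Choose $\ell$ with $J^T\ell=\lambda_+\ell$ and $\ell\cdot Q\ell=2\lambda_+$. The graph $p=-(\ell\cdot x)\ell$ is invariant under the linearised flow, whose generator on it is $J-Q\ell\otimes\ell$. This matrix agrees with $J$ on the stable space $\ell^\perp$ of $J$, and it multiplies $\ell\cdot x$ by $-\lambda_+$. So the graph is the stable space. The stable manifold is therefore the graph of $-DU_\nu$ for a smooth $U_\nu$ with $U_\nu(x_*)=0$ and $D^2U_\nu(x_*)=\ell\otimes\ell$.

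Let $\Sigma$ be the local stable hypersurface of $F$ at $x_*$. The stable manifold contains $\Sigma\times\{0\}$, so $U_\nu$ and $DU_\nu$ vanish on $\Sigma$. By Taylor's formula $U_\nu=\zeta_\nu^2/2$, with $\zeta_\nu$ a smooth defining function of $\Sigma$. Points on the two sides of $\Sigma$ follow the two branches of the unstable curve. By (A1) we can choose the sign of $\zeta_\nu$ so that (a) holds.

On $\Sigma$ the field $E_*$ equals $F$ and is tangent to $\Sigma$. So $\zeta_\nu$ divides $E_*\cdot D\zeta_\nu$, and (b) follows from the linearisation. Finally $\kappa_{-U_\nu}(x_*)=-\frac12\ell\cdot Q\ell=-\lambda_+$.
\end{proof}

Since $V\le S$ along $\gamma$, the instanton could meet $\partial\Omega$ only at $x_*$, where its lift would be at rest. Hence $\gamma\subset\Omega$. We take $B_*$ so small that $\gamma\cap B_*$ is a terminal arc, with lift in the local stable manifold. On this arc $V+U=S$ and $U>0$. As $V$ is nondecreasing along $\gamma$, we get $V<S$ on all of $\gamma$.

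\begin{prop}\label{quasi}
(a) $V$ is smooth near $\{\bar x\}\cup\gamma(\R)$, and there the graph of $DV$ lies in the unstable manifold of $(\bar x,0)$. Moreover $D^2V(\bar x)>0$, and $V>0$ away from $\bar x$.

(b) $V+U\ge S$ in $B_*$, with equality exactly on $\gamma\cup\{x_*\}$. On $\gamma\cap B_*$ the kernel of $D^2(V+U)\ge0$ is $\R\dot\gamma$.
\end{prop}

\begin{proof}
\emph{Step 1 (Near the sink).} The unstable space at $(\bar x,0)$ is the graph of the matrix $Z>0$ determined by
\begin{equation}\label{lyap}
JZ^{-1}+Z^{-1}J^T+Q=0 .
\end{equation}
So the local unstable manifold is the graph of $DV^0$, with $V^0(\bar x)=0$ and $D^2V^0(\bar x)=Z$. We have $\bar L(x,q)\ge DV^0\cdot q$, with equality along the characteristics issuing from $\bar x$. Hence $V=V^0$ near a small sublevel set $B_0=\{V^0\le\eta_0\}$, and $V\ge\eta_0$ outside $B_0$.

\emph{Step 2 (Along the instanton).} Let $V^1\ge V$ be smooth and equal to $V$ on $B_0$. Put
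\[
v(t,x)=\min\Big\{V^1(\xi(0))+\int_0^t\bar L(\xi,\dot\xi)\,ds\ \Big|\ \xi(t)=x\Big\}\ \ge V(x).
\]
Fix $S'<S$. The set $K'=\{x\in\bar\Omega: V\le S'\}$ is compact in $\Omega$. For small $s>0$, (A1) gives $\bH(x,sDG_0)\le-c|F|^2$, so that $\bar L(x,q)\ge sDG_0\cdot q+c|F|^2$ in $D$. Hence there is $t_0$ such that any path in $K'$ with action at most $S'$ spends a time at most $t_0$ outside $B_0$.

Let $x\in\Omega$ with $V(x)<S'$. An almost optimal path from $\bar x$ to $x$ stays in $K'$. Replace its part before the last visit to $B_0$ by a characteristic. This shows that $v(t,x)=V(x)$ for $t\ge t_0$. A minimiser for $v(t_0+1,x)$ also stays in $K'$, so it visits $B_0$. Thus $x$ is the endpoint of an optimal path issuing from $\bar x$. The lift of this path lies in the unstable manifold, and it ends at $(x,DV(x))$ if $V$ is differentiable at $x$.

Given $t$, take $S'>V(\gamma(t+1))$ and increase $t_0$ so that $\gamma(t-t_0)\in B_0$. Then $\gamma|_{[t-t_0,t+1]}$ is a minimiser for $v(t_0+1,\gamma(t+1))$. By Lemma \ref{jacobi}, $v$ is smooth near $(t_0,\gamma(t))$. This proves (a).

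\emph{Step 3 (Near the saddle).} The trajectory of $E_*$ from $x\in B_*$ to $x_*$ has action $U(x)$. So $V+U\ge S$. Suppose that equality holds at some $x\ne x_*$. If $x\notin\Omega$, then $V(x)\ge S$, hence $U(x)=0$ and $x\in\partial\Omega$, against (A2). So $x\in\Omega$ and $V(x)<S$. The optimal path of Step 2, followed by the trajectory of $E_*$, is an instanton, and therefore $x\in\gamma$. The last assertion restates (A3), because the two tangent spaces are the graphs of $D^2V$ and $-D^2U$.
\end{proof}

Let $\cO\subset D$ be the basin of the sink $\bar x$ for the field $E=-\bH_p(x,DV)$, within the neighbourhood given by (a). It is open and contains $\gamma$.

On every compact subset of $\cO$ and for $\nu$ near $\nu_0$, the unstable manifold for $\bH_\nu$ is still the graph of a smooth gradient $DV_\nu$, with $V_\nu(\bar x)=0$. We keep the name $E$ for $-\bH_{\nu,p}(x,DV_\nu)$. The sets $\cO_K$ of Lemma \ref{sink} remain forward invariant for $E$ and attracted to $\bar x$.

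By transversality the heteroclinic orbit persists as well. On its projection $\gamma_\nu$ we have $DV_\nu=-DU_\nu$, so $V_\nu+U_\nu$ is equal there to a constant $S(\nu)$. This constant is the action of $\gamma_\nu$, it is smooth in $\nu$, and $S(\nu_0)=S$. Near any compact arc of $\gamma\cap B_*$, the function $V_\nu+U_\nu$ is minimal exactly on $\gamma_\nu$, with positive definite transversal Hessian.

\begin{lem}\label{G}
There is a smooth function $G(x)$ with $G(\bar x)=0$ such that, for $\nu$ near $\nu_0$,
\begin{equation}\label{strict}
\bH_\nu(x,DG)\le-c|F|^2\ \text{ in }\bar D,\qquad \tr(\bH_{\nu,pp}D^2G)(x_*)<0 .
\end{equation}
\end{lem}

\begin{proof}
By convexity, $0=\bH(x,-DU)\ge-F\cdot DU$ in $B_*$. Let $\chi\in C_c^\infty(B_*)$ be nonnegative and equal to $1$ near $x_*$. Let $\vartheta$ be smooth, bounded and nondecreasing, with $\vartheta(s)=s$ near $0$. Put
\[
G_1=G_0-G_0(\bar x)-R\chi\,\eta\,\vartheta(U/\eta).
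\]
For $R$ large the trace condition holds for $G_1$. For $\eta$ small, $F\cdot DG_1\le-\frac12|F|^2$. This forces $DG_1=0$ at the zeros of $F$, so $|DG_1|\le C|F|$. Take $G=sG_1$ with $s>0$ small.
\end{proof}

\section{Two approximate solutions}\label{s5}
Formal series in $\eps$ are summed by Borel's lemma. The resulting expansions hold with all derivatives in $(x,y)$, uniformly in $\nu$.

\subsection{The density along the instanton}
Fix a small ball $B$ centred at $\bar x$ such that the closure of the double ball $2B$ lies in $\cO\cap\Omega$ and $D^2V>0$ on it. With all functions evaluated at $(x,DV_\nu(x))$, set
\[
\Theta=\tr\bH_{xp}+\tfrac12\tr(\bH_{pp}D^2V_\nu)-\beta .
\]

\begin{prop}\label{wkb}
On every compact subset of $\cO\times\T$ containing $2B\times\T$ there is a positive function
\[
\tilde\rho\sim(2\pi\eps)^{-n/2}e^{-V_\nu/\eps}\sum_{k\ge0}\eps^kr_k,
\]
with $r_k$ smooth, such that $\cL^*\tilde\rho=O(\eps^\infty)\tilde\rho$ and $\int_{B\times\T}\tilde\rho=1$. Moreover $r_0=A(x)\vp^*$, where for $\nu=\nu_0$
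\begin{equation}\label{A}
A(\gamma(t))=\sqrt{\det D^2V(\bar x)}\,\exp\Big(-\int_{-\infty}^t\Theta(\gamma(s))\,ds\Big).
\end{equation}
\end{prop}

\begin{proof}
We first solve $\cL^*\tilde\rho=\Lambda\tilde\rho$ formally, with an unknown series $\Lambda=\sum_{k\ge1}\eps^k\Lambda_k(\nu)$. By \eqref{conj} this means $r_0=A\vp^*$ and
\[
\cA^*r_{k+1}+\cM^*_{V_\nu}r_k+\cN^*r_{k-1}=\sum_{j=1}^k\Lambda_jr_{k-j},\qquad k\ge0,\quad r_{-1}=0 .
\]
By Proposition \ref{cell}(d), the $k$-th equation determines a smooth $r_{k+1}$, up to a term $A_{k+1}(x)\vp^*$, provided its pairing with $\vp$ vanishes. By \eqref{transp} and \eqref{beta} these conditions read
\[
E\cdot D\log A=\Theta,\qquad E\cdot D(A_k/A)=g_k+\Lambda_k\quad(k\ge1),
\]
where $g_k(x)$ is smooth and known from the previous steps. Multiplying \eqref{lyap} by $Z$ and taking the trace gives $\Theta(\bar x)=0$. We choose $\Lambda_k=-g_k(\bar x)$. Then Lemma \ref{sink}(ii) solves all these equations.

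After summation, $\cL^*\tilde\rho=(\Lambda+O(\eps^\infty))\tilde\rho$. Let $\chi\in C_c^\infty(2B)$ be equal to $1$ on $B$. Since $\int\chi\cL^*\tilde\rho=\int\tilde\rho\,\cL\chi$ is exponentially small, $\Lambda=O(\eps^\infty)$. Finally we divide $\tilde\rho$ by its integral over $B\times\T$. By Laplace's method this preserves the form of the expansion and gives $A(\bar x)=\sqrt{\det D^2V_\nu(\bar x)}$.
\end{proof}

\subsection{The crossing probability at the saddle}
Let $\Phi$ be the standard normal distribution function.

\begin{prop}\label{comm}
There are regular functions $c_k$ on $B_*\times\T$ such that
\[
q\sim\Phi\Big(\frac{\zeta_\nu}{\sqrt\eps}\Big)+\sqrt{\frac\eps{2\pi}}\,e^{-U_\nu/\eps}\sum_{k\ge0}\eps^kc_k
\]
satisfies $\cL q=O(\eps^\infty)e^{-U_\nu/\eps}$, locally uniformly. On compact subsets of $\{\zeta_\nu<0\}$,
\begin{equation}\label{qexp}
q\sim\sqrt{\frac\eps{2\pi}}\,e^{-U_\nu/\eps}\sum_{k\ge0}\eps^k\tilde c_k,\qquad \tilde c_0=A_*(x)\vp,
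\end{equation}
where the $\tilde c_k$ are regular and $A_*=|\zeta_\nu|^{-1}+O(1)$ as $x\to x_*$.
\end{prop}

\begin{proof}
We drop the subscript $\nu$ and evaluate at $p=-DU=-\zeta D\zeta$. A direct computation gives
\[
\cL\,\Phi(\zeta/\sqrt\eps)=\sqrt{\frac\eps{2\pi}}\,e^{-U/\eps}\big(\eps^{-1}g+\cN\zeta\big),\qquad g=f\cdot D\zeta-\zeta|\sigma^TD\zeta|^2 .
\]
So we must solve
\[
\c A c_0=-g,\qquad \cA c_{k+1}+\cM_{-U}c_k+\cN c_{k-1}=0\quad(k\ge0),\qquad\text{where } c_{-1}:=\zeta .
\]
Now $\zeta g=-h=-\cA1$ and $\bH=0$. Hence $\langle\vp^*,g\rangle=0$ where $\zeta\neq0$, and everywhere by continuity. The first equation thus has a regular solution.

Each $c_k$ is determined up to a term $a_k(x)\vp$. By \eqref{transp}, the solvability of the next equation amounts to $E_*\cdot Da_k+\kappa_{-U}a_k=g_k$, with $g_k$ known and smooth. This is solved by Lemma \ref{sink}(ii) and Proposition \ref{saddle}(c).

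The expansion of $\Phi$ at $-\infty$ gives \eqref{qexp}, with $\tilde c_0=c_0-1/\zeta$. Since $\cA\tilde c_0=-g-h/\zeta=0$, we have $\tilde c_0=A_*\vp$, where $A_*=\langle1,c_0\rangle-1/\zeta$.
\end{proof}

\section{The quasi-stationary density}\label{s6}
We write $B_\eps=\{|x-\bar x|\le R_0\sqrt\eps\}$, where the constant $R_0$ is taken as large as needed. Let $\psi$ be any smooth function with $\psi(\bar x)=0$ that satisfies \eqref{strict}. Then $D\psi$ vanishes at $\bar x$ and $x_*$, and $\kappa_\psi<0$ near $x_*$. So Lemma \ref{test} gives
\begin{equation}\label{super}
\cL e_\psi\le-c\,e_\psi\ \text{ in }(\bar D\setminus B_\eps)\times\T,\qquad e_\psi+|\cL e_\psi|\le C\ \text{ in }B_\eps\times\T .
\end{equation}

\subsection{A large deviation bound}
\begin{prop}\label{ld}
We have $\lambda_\eps\le e^{-c/\eps}$ and $\int\rho\,e^{V/\eps}\le e^{o(1)/\eps}$.
\end{prop}

\begin{proof}
The function $G$ of Lemma \ref{G} decreases along the trajectories of $F$, so $G\ge2\eta>0$ on $\partial B$. Put $g=1-e^{-\eta/\eps}e_G$. It is negative on $\partial B\times\T$ and at least $\frac12$ on $B_\eps\times\T$. By \eqref{super}, $\cL g\ge-Ce^{-\eta/\eps}g$ on the part of $B\times\T$ where $g>0$. If $\lambda_\eps>Ce^{-\eta/\eps}$, the maximum principle would give $g\le0$ there. This proves the first claim.

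Now fix any small $\eta>0$. Let $\vartheta(0)=0$, with $\vartheta'=0$ on $[-\eta,\eta]\cup[S-\eta,S+\eta]$ and $\vartheta'=1$ elsewhere. Since $\bH_{\nu_0}$ is convex in $p$ and vanishes at $p=0$, the function $\vartheta(V)$ is an a.e.\ subsolution of $\bH_{\nu_0}\le0$. It is constant near $\bar x$ and near $x_*$.

Let $V'$ be a fine mollification of $\vartheta(V)$. It is constant on fixed neighbourhoods of these two points. By Jensen's inequality, $\bH_\nu(x,DV')$ has an arbitrarily small positive part in $\bar D$ if the mollification is fine enough and $\nu$ is near $\nu_0$. By convexity, $\psi=(1-\eta)V'+\eta G$ then satisfies \eqref{strict}, with a constant depending on $\eta$. Moreover $\psi(\bar x)=0$ and $\psi\ge V-C\eta$, with $C$ independent of $\eta$.

From \eqref{green} and \eqref{super} we get $(c_\eta-\lambda_\eps)\int\rho\,e_\psi\le C_\eta$. Since $\lambda_\eps\to0$ and $\eta$ is arbitrary, the second claim follows.
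\end{proof}

\subsection{The sharp estimate}
Define the time-reversed generator
\[
\hat\cL R=\tilde\rho^{-1}\big(\cL^*(\tilde\rho R)-R\,\cL^*\tilde\rho\big).
\]
It has the same second order part as $\cL$, a polynomially bounded drift, and no term of order zero. Also $\hat\cL^*\tilde\rho=-\cL^*\tilde\rho$.

\begin{lem}\label{level}
Let $(\cG,\cO')$ be either $(\cL,\Omega)$ or $(\hat\cL,\cO)$. Let $R=R_\eps$ be smooth functions such that, on compact subsets of $\cO'\times\T$,
\[
|R|\le e^{o(1)/\eps},\qquad |\cG R|\le O(\eps^\infty)(1+|R|).
\]
If $\bar R:=\int_{B\times\T}R\tilde\rho$ is bounded, then $R=\bar R+O(\eps^\infty)$ on compact subsets of $\cO'\times\T$.
\end{lem}

\begin{proof}
Put $u=R-\bar R$. Then $\cG u=k_1+k_2u$, with bounded functions $k_1,k_2=O(\eps^\infty)$.

\emph{Step 1 (Near the sink).} By \eqref{ell},
\[
\cG(u^2)\ge2u\,\cG u+2\theta\big(\eps|D_xu|^2+|D_yu|^2\big).
\]
Integrate against $\chi\tilde\rho$, where $0\le\chi\in C_c^\infty(2B)$ equals $1$ on $B$. In $B$ we have $\cG^*\tilde\rho=O(\eps^\infty)\tilde\rho$. In $2B\setminus B$ the function $\tilde\rho$ is exponentially small, while $u^2\le e^{o(1)/\eps}$. Hence
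\[
\int_{B\times\T}\big(\eps|D_xu|^2+|D_yu|^2\big)\tilde\rho\le O(\eps^\infty)\Big(1+\int_{B\times\T}u^2\tilde\rho\Big).
\]
On $B\times\T$ the density $\tilde\rho$ is comparable to $\eps^{-n/2}e^{-V_\nu/\eps}$, with $V_\nu$ uniformly convex. The Brascamp--Lieb inequality \cite{BL} in $x$ and the Poincar\'e inequality in $y$ bound the left side from below by $c\int_{B\times\T} u^2\tilde\rho$. So $\int_{B\times\T}u^2\tilde\rho=O(\eps^\infty)$. Since $\tilde\rho\ge c$ on $2B_\eps\times\T$, Lemma \ref{local} gives $u=O(\eps^\infty)$ on $B_\eps\times\T$.

\emph{Step 2 (Propagation).} Let $K\subset\cO'$ be compact. Take $G_K$, $\cO_K$ and $l$ from Lemma \ref{sink}(i), for the field $F$ in the first case and for $E$ in the second. For small $s>0$, in $\cO_K$ we have respectively
\[
\bH_\nu(x,sDG_K)\le-c|x-\bar x|^2,\qquad \bH_\nu(x,DV_\nu-sDG_K)\le-c|x-\bar x|^2 .
\]
Accordingly, put $\Psi=e_{sG_K}$ or $\Psi=\eps^{-n/2}e^*_{V_\nu-sG_K}/\tilde\rho$. In both cases $\Psi$ is comparable to $e^{sG_K/\eps}$, and Lemma \ref{test} gives $\cG\Psi\le-\Psi$ in $\mathcal Q=(\cO_K\setminus B_\eps)\times\T$. Hence also $\cG\log\Psi\le-1$ in $\mathcal Q$.

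Choose $l'$ with $s\max_KG_K<l'<sl$. For any $N$ set
\[
\bar u=\eps^N(\eps^{-1}+\log\Psi)+e^{-l'/\eps}\Psi>0 .
\]
For small $\eps$ we have $(\cG-k_2)\bar u<-|k_1|$ in $\mathcal Q$. On $\partial \mathcal Q$ we have $\bar u\ge|u|$, by Step 1 on the inner part and by $|u|\le e^{o(1)/\eps}$ on the outer part. The maximum principle, applied to $\pm u/\bar u$, gives $|u|\le\bar u$ in $\mathcal Q$. On $K$ we have $\bar u=O(\eps^{N-1})$, which concludes the proof.
\end{proof}

\begin{cor}\label{sharp}
$\rho=(1+O(\eps^\infty))\tilde\rho$ on compact subsets of $\cO\times\T$.
\end{cor}

\begin{proof}
Let $R=\rho/\tilde\rho$. Then $\hat\cL R=(-\lambda_\eps+O(\eps^\infty))R$. Proposition \ref{ld} and Lemma \ref{local} give $\rho\le e^{(-V+o(1))/\eps}$ locally uniformly in $D\times\T$, so $R\le e^{o(1)/\eps}$. Proposition \ref{ld} also gives $\bar R=\int_{B\times\T}\rho=1-O(e^{-c/\eps})$. Apply Lemma \ref{level}.
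\end{proof}

\section{The Eyring--Kramers law}\label{s7}
\begin{thm}\label{main}
Let $\alpha\ge2$ and $\nu=\eps^{\alpha/2-1}$, and assume (A1)--(A3).

i) There are smooth functions $C_k$, defined near $\nu_0$, such that for every $N$
\[
\lambda_\eps=e^{-S(\nu)/\eps}\Big(\sum_{k<N}\eps^kC_k(\nu)+O(\eps^N)\Big).
\]

ii) The following limit exists, is finite and positive, and gives the leading coefficient:
\begin{equation}\label{C0}
C_0(\nu_0)=\frac{\lambda_+}{2\pi}\lim_{t\to+\infty}\frac{\sqrt{\det D^2V(\bar x)}\;\exp\big(-\int_{-\infty}^t\Theta(\gamma(s))\,ds\big)}{\sqrt{\det\big(D^2V+D^2U+D\zeta\otimes D\zeta\big)(\gamma(t))}} .
\end{equation}
If $D^2V(\gamma(t))$ tends to an invertible matrix $Z_*$, this is formula \eqref{EK}.

iii) For every $k\ge1$,
\[
E_{x,y}[T^k]=k!\,\lambda_\eps^{-k}\big(1+O(\eps^\infty)\big),
\]
uniformly for $x$ in compact subsets of $\Omega$ and $y\in\T$. In particular $\lambda_\eps T$ converges in law to an exponential variable of mean one.
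\end{thm}

\begin{proof}
\emph{Step 1 (The test function).} Let $\chi\in C_c^\infty(B_*)$ with $0\le\chi\le1$ and $\chi=1$ near $x_*$. Put $\mathcal T=\supp\chi\cap\supp(1-\chi)$. By (A2) the set
\[
K=\{x\in\bar\Omega:V\le S\}\cap\supp(1-\chi)
\]
is compact in $\Omega$. Let $\chi_1\in C_c^\infty(\Omega)$ be equal to $1$ near $K$, and define
\[
g=\chi\,(1-q)+(1-\chi)\chi_1 .
\]
This function is bounded, has compact support in $D\times\T$, and equals $1$ near $\{\bar x\}\times\T$. By \eqref{green} and Proposition \ref{ld},
\begin{equation}\label{flux}
\lambda_\eps\big(1+O(\eps^\infty)\big)=-\int\rho\,\cL g=\int\rho\,\chi\cL q+\int\rho\,I,\qquad I:=-\cL g-\chi\cL q .
\end{equation}

\emph{Step 2 (Reduction to the overlap).} The function $I$ is polynomially bounded and vanishes for $x\notin\supp(1-\chi)$. Near a point $x\in\supp(1-\chi)$ there are three cases.

\begin{itemize}
\item $x\in\bar\Omega$ and $V(x)>S$. Then $|I|e^{-V/\eps}\le e^{-(S+c)/\eps}$ near $x$.
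\item $x\notin\bar\Omega$. Then $\chi_1=0$ and $I=-[\cL,\chi](1-q)$ near $x$. This vanishes unless $x\in\mathcal T$. In that case $\zeta(x)>0$, and $Ie^{U_\nu/\eps}$ is polynomially bounded near $x$.
\item $x\in K$. Then $\chi_1=1$ and $I=[\cL,\chi]q$ near $x$. This vanishes unless $x\in\mathcal T$. In that case $\zeta(x)<0$, and again $Ie^{U_\nu/\eps}$ is polynomially bounded near $x$.
\end{itemize}

Let $\mathcal U\Subset\cO$ be a small neighbourhood of the compact set $\gamma\cap\mathcal T\subset K$. By Proposition \ref{quasi}(b), $V+U\ge S+c$ on $\mathcal T\setminus\mathcal U$. Recall that $U_\nu\to U$ and $S(\nu)\to S$. By compactness and Proposition \ref{ld}, the points outside $\mathcal U$ contribute $O(e^{-(S(\nu)+c)/\eps})$ to $\int\rho I$.

To estimate $\int\rho\,\chi\cL q$, put $e=e_{-U_\nu}$. By Lemma \ref{test} and Proposition \ref{saddle}(c), $(\cL+\lambda_\eps)e\le-ce$ on $\supp\chi$. So \eqref{green}, applied to $\chi e$, yields
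\[
c\int\rho\,\chi e\le\int_{\mathcal T\times\T}\rho\,\big|[\cL,\chi]e\big|\le C\eps^{-N_0}e^{-S(\nu)/\eps}
\]
for some $N_0$. Here we used Corollary \ref{sharp} and $V_\nu+U_\nu\ge S(\nu)$ in $\mathcal U$, and Proposition \ref{ld} outside $\mathcal U$. By Proposition \ref{comm}, the first integral on the right of \eqref{flux} is therefore $O(\eps^\infty)e^{-S(\nu)/\eps}$. Using Corollary \ref{sharp} once more, we arrive at
\begin{equation}\label{flux2}
\lambda_\eps=\int_{\mathcal U\times\T}\tilde\rho\,[\cL,\chi]q+O(\eps^\infty)e^{-S(\nu)/\eps}.
\end{equation}

\emph{Step 3 (Laplace's method).} By \eqref{conj},
\[
[\cL,\chi]\big(e^{-U_\nu/\eps}u\big)=e^{-U_\nu/\eps}\big(D\chi\cdot\cA_pu+\eps[\cN,\chi]u\big).
\]
The coefficients in \eqref{qexp} are regular. So the integrand in \eqref{flux2} is
\[
(2\pi\eps)^{-n/2}\sqrt{\eps/2\pi}\;e^{-(V_\nu+U_\nu)/\eps}
\]
times a series in $\eps$ with smooth coefficients. The phase has a transversally nondegenerate minimum along $\gamma_\nu$. Laplace's method in the $n-1$ transversal directions produces a factor $(2\pi\eps)^{(n-1)/2}$ and proves i).

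On $\gamma$ we have $DV=-DU$, so $\vp^*$ in $r_0$ and $\vp$ in $\tilde c_0$ are evaluated at the same momentum. After integration in $y$, the leading amplitude is
\[
AA_*\,D\chi\cdot\langle\vp^*,\cA_p\vp\rangle=AA_*\,D\chi\cdot\dot\gamma .
\]
Let $M=D^2(V+U)$, and let $\det_\perp M$ be its determinant on $\dot\gamma^\perp$. We obtain
\[
C_0(\nu_0)=\frac1{2\pi}\int\mathcal C(t)\,\frac{d}{dt}\chi(\gamma(t))\,dt,\qquad \mathcal C(t)=\frac{AA_*|\dot\gamma|}{\sqrt{\det_\perp M}} .
\]
The left side equals $\lim\lambda_\eps e^{S(\nu)/\eps}$, so it does not depend on $\chi$. Letting $\chi\circ\gamma$ approach a step function, we get $\mathcal C(t)=2\pi C_0(\nu_0)$ for all large $t$. This constant is positive, since $A>0$ and $A_*>0$ near $x_*$.

As $M\dot\gamma=0$, we have $\det(M+D\zeta\otimes D\zeta)=\det_\perp M\,(D\zeta\cdot\dot\gamma)^2/|\dot\gamma|^2$. Hence
\[
\mathcal C(t)=\frac{A\,A_*\,D\zeta\cdot\dot\gamma}{\sqrt{\det(M+D\zeta\otimes D\zeta)}} .
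\]
By Propositions \ref{saddle}(b) and \ref{comm}, $A_*D\zeta\cdot\dot\gamma\to\lambda_+$ as $t\to+\infty$. Together with \eqref{A}, this proves \eqref{C0}.

Suppose now that $D^2V(\gamma(t))\to Z_*$ with $Z_*$ invertible. Both $D^2U$ and $D\zeta\otimes D\zeta$ tend to $\ell\otimes\ell$. The function $s\mapsto\det(Z_*+s\,\ell\otimes\ell)$ is affine, and it vanishes at $s=1$ because $M$ is singular. Its value at $s=2$ is therefore $-\det Z_*$, and \eqref{EK} follows.

\emph{Step 4 (The moments).} The functions $u_k=\lambda_\eps^kE_{x,y}[T^k]/k!$ satisfy $u_0=1$ and, for $k\ge1$,
\[
\cL u_k=-\lambda_\eps u_{k-1}\ \text{ in }D\times\T,\qquad u_k=0\ \text{ on }\partial D\times\T .
\]
By \eqref{green}, $\int\rho u_k=1$, so $\max u_k\ge1$. Assume by induction that $u_{k-1}\le2$, and put $R=u_k/\max u_k$. Then $|\cL R|\le2\lambda_\eps$, and Lemma \ref{level} gives $R=\bar R+O(\eps^\infty)$ locally uniformly in $\Omega\times\T$.

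By \eqref{super}, $\cL\log e_G\le-c$ outside $B_\eps\times\T$, and $\log e_G=O(1/\eps)$. The maximum principle then gives
\[
1=\max R\le\max_{B_\eps\times\T}R+C\lambda_\eps/\eps .
\]
So $\bar R=1+O(\eps^\infty)$. Since $\rho$ has exponentially small mass outside $B\times\T$, we get $1/\max u_k=\int\rho R=1+O(\eps^\infty)$. This closes the induction and proves iii), the exponential law being determined by its moments.
\end{proof}

\section{Irreversible diffusions and the error of averaging}\label{s8}
\subsection{Diffusions with one time scale}
For $m=0$ we have $\bH=|\sigma^Tp|^2+f\cdot p$ and $\beta=0$, and Theorem \ref{main} reads as follows.

\begin{cor}\label{one}
Let $dX_t=f(X_t)\,dt+\sqrt{2\eps}\,\sigma(X_t)\,dW_t$ satisfy (A1)--(A3), and put $a=\sigma\sigma^T$. Then for $x\in\Omega$
\[
E_x[T]=C_0^{-1}e^{V(x_*)/\eps}\,(1+O(\eps)),
\]
where $C_0$ is given by \eqref{C0} with
\[
\Theta=\operatorname{div}f+2\sum_{i,j}\partial_ia_{ij}\,\partial_jV+\tr(aD^2V).
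\]
If $D^2V$ has an invertible limit along $\gamma$, then $C_0$ is the constant \eqref{EK} predicted in \cite{BR}.
\end{cor}

\begin{oss}
The limit in \eqref{C0} cannot be dispensed with. Along $\gamma$ the momentum is $p=-\zeta D\zeta$, so $D^2V\dot\gamma=\dot p=O(|\zeta|)=O(|D\zeta\cdot\dot\gamma|)$. If the instanton reaches the saddle tangentially to $\partial\Omega$, this is $o(|\dot\gamma|)$, and $D^2V$ has no invertible limit. According to \cite{MS}, this is the typical behaviour in the plane when the stable eigenvalue of $DF(x_*)$ is smaller than $\lambda_+$ in modulus.
\end{oss}

\subsection{The supercritical regime}
For $\alpha>2$, assumptions (A1)--(A3) involve only the averaged diffusion
\[
d\bar X_t=F(\bar X_t)\,dt+\sqrt{2\eps}\,\bar\sigma(\bar X_t)\,dW_t,\qquad \bar\sigma^2=\int_\T\sigma\sigma^Td\mu_x ,
\]
whose Hamiltonian is $\bH_0$. Let $\bar T$ be its exit time from $D$, and let $S_j=S^{(j)}(0)/j!$. Let $w$ solve $\cB_xw=\bH_0-h$.

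\begin{cor}\label{thresh}
Let $\alpha>2$ and assume (A1)--(A3). Then for $x\in\Omega$
\[
\frac{E_{x,y}[T]}{E_x[\bar T]}=(1+o(1))\exp\Big(\sum_{1\le j\le2/(\alpha-2)}S_j\,\eps^{\,j(\alpha-2)/2-1}\Big).
\]
With the integrands evaluated along the lift of $\gamma$,
\[
S_1=-2\int_\R\int_\T(\tau\sigma^Tp)\cdot D_yw\,d\mu_x\,dt .
\]
If $\tau\sigma^T\equiv0$, then $S_j=0$ for odd $j$, and
\[
S_2=-\int_\R\int_\T|\tau^TD_yw|^2\,d\mu_x\,dt .
\]
\end{cor}

\begin{proof}
At $\nu=0$ we have $\beta=0$, so $C_0(0)$ is the constant of Corollary \ref{one} for $\bar X$. The first formula follows by expanding $S(\nu)$ at $0$.

Differentiate $\bH_\nu(x,DV_\nu)=0$ and $\bH_\nu(x,-DU_\nu)=0$ with respect to $\nu$, and integrate along $\gamma$ from $\bar x$ and from $x_*$ respectively. Adding the results gives $S'(0)=-\int_\R\partial_\nu\bH\,dt$. With $\vp=1+\nu^2w$, the cell problem reads
\[
\cB_xw+2\nu(\tau\sigma^Tp)\cdot D_yw+(h-\bH)(1+\nu^2w)=0 .
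\]
Differentiating at $\nu=0$ and integrating against $\mu_x$ gives the formula for $S_1$.

If $\tau\sigma^T\equiv0$, all objects are smooth functions of $\nu^2$, and we may differentiate in $\nu^2$ instead. The derivative of $\bH$ is then
\[
\int(h-\bH_0)w\,d\mu_x=-\int w\,\cB_xw\,d\mu_x=\int|\tau^TD_yw|^2d\mu_x . \qedhere
\]
\end{proof}

\begin{oss}
If $S_1\neq0$, the averaged diffusion gives the correct asymptotics of $E[T]$ exactly when $\alpha>4$. In the uncorrelated case $S_2<0$, unless $h$ is independent of $y$ all along the instanton. Apart from this exception, averaging is correct exactly when $\alpha>3$, and for $2<\alpha<3$ it overestimates the escape time by a factor $\exp\big((|S_2|+o(1))\eps^{\alpha-3}\big)$.
\end{oss}

\appendix
\section{}
We collect here three standard facts used above.

\begin{lem}\label{sink}
Let $E$ be a smooth vector field on an open set $\cO$, with flow $\Xi_t$. Suppose that all forward trajectories stay in $\cO$ and tend to a hyperbolic sink $x_0$.

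(i) For every compact $K\subset\cO$ there are an open set $\cO_K$ with $K\cup\{x_0\}\subset\cO_K\Subset\cO$, a smooth function $G_K\ge0$ and a number $l>0$ such that
\[
G_K(x_0)=0,\qquad E\cdot DG_K\le-|x-x_0|^2,\qquad G_K<l\text{ in }\cO_K,\qquad G_K=l\text{ on }\partial\cO_K .
\]

(ii) Let $g,\kappa$ be smooth, and assume either that $\kappa\equiv0$ and $g(x_0)=0$, or that $\kappa(x_0)<0$. Then
\[
u=-\int_0^\infty e^{\int_0^t\kappa(\Xi_s)ds}g(\Xi_t)\,dt
\]
is a smooth solution of $E\cdot Du+\kappa u=g$. It depends smoothly on parameters that leave $x_0$ fixed.
\end{lem}

\begin{proof}
All derivatives of $\Xi_t-x_0$ decay exponentially, locally uniformly, which gives (ii). For (i), let $K'$ be the union of $\{x_0\}$ and the forward orbit of $K$, and choose an open set $\cO'$ with $K'\subset\cO'\Subset\cO$. Let $\chi\ge0$ be smooth, zero on $K'$, and equal to $1$ near $\partial\cO'$. Put
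\[
G_K=\int_0^\infty\big(|\Xi_t-x_0|^2+R\chi(\Xi_t)\big)dt .
\]
For large $R$ there is $l$ with $\max_KG_K<l<\min_{\partial\cO'}G_K$. Take $\cO_K=\{x\in\cO':G_K<l\}$.
\end{proof}

The next result is the classical regularity of a value function away from singular and conjugate points; see \cite[Section 6.4]{CS}. For the quasipotential of a one-scale diffusion it was used in \cite{DD}.

\begin{lem}\label{jacobi}
Let $\bar L(x,q)$ be smooth and uniformly superlinear in $q$, with $\bar L_{qq}>0$. Let $V^1$ be smooth and bounded below, and define $v$ as in the proof of Proposition \ref{quasi}. If $\xi$ is a minimiser for $v(t_1,x)$, then $v$ is smooth near $(t,\xi(t))$ for every $0<t<t_1$.
\end{lem}

\begin{lem}\label{local}
Let $\cG$ have the same second order part as $\cL$ and polynomially bounded lower order coefficients. There is $N$ such that
\[
|u(x_0,y_0)|\le C\eps^{-N}\big(\|u\|_{L^1}+\|\cG u\|_{L^\infty}\big),
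\]
where the norms are taken on $\{|x-x_0|<\eps\}\times\T$.
\end{lem}

\begin{proof}
Put $x=x_0+\eps^jx'$ and $y=y_0+\eps^{j-1}\nu^{-1}y'$. For large $j$, the operator $\eps^{2j-1}\cG$ is uniformly elliptic with bounded coefficients in the unit ball of the new variables, by \eqref{ell}. Apply the local maximum principle \cite[Theorem 9.20]{GT} to $\pm u$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCG} M. Bardi, A. Cesaroni, D. Ghilli, \emph{Large deviations for some fast stochastic volatility models by viscosity methods}, Discrete Contin. Dyn. Syst. 35 (2015); arXiv:1405.3206.
\bibitem{BLM} J.-F. Bony, D. Le Peutrec, L. Michel, \emph{Eyring--Kramers law for Fokker--Planck type differential operators}, J. Eur. Math. Soc. (2025).
\bibitem{BGTV} F. Bouchet, T. Grafke, T. Tangarife, E. Vanden-Eijnden, \emph{Large deviations in fast-slow systems}, J. Stat. Phys. 162 (2016).
\bibitem{BR} F. Bouchet, J. Reygner, \emph{Generalisation of the Eyring--Kramers transition rate formula to irreversible diffusion processes}, Ann. Henri Poincar\'e 17 (2016).
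\bibitem{BEGK} A. Bovier, M. Eckhoff, V. Gayrard, M. Klein, \emph{Metastability in reversible diffusion processes I}, J. Eur. Math. Soc. 6 (2004).
\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976).
\bibitem{CS} P. Cannarsa, C. Sinestrari, \emph{Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control}, Birkh\"auser, 2004.
\bibitem{Day} M. V. Day, \emph{Recent progress on the small parameter exit problem}, Stochastics 20 (1987).
\bibitem{DD} M. V. Day, T. A. Darden, \emph{Some regularity results on the Ventcel--Freidlin quasi-potential function}, Appl. Math. Optim. 13 (1985).
\bibitem{E} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).
\bibitem{FS} A. Fathi, A. Siconolfi, \emph{PDE aspects of Aubry--Mather theory for quasiconvex Hamiltonians}, Calc. Var. Partial Differential Equations 22 (2005).
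\bibitem{FK} J. Feng, T. G. Kurtz, \emph{Large Deviations for Stochastic Processes}, AMS, 2006.
\bibitem{FW} M. I. Freidlin, A. D. Wentzell, \emph{Random Perturbations of Dynamical Systems}, 3rd ed., Springer, 2012.
\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{HKN} B. Helffer, M. Klein, F. Nier, \emph{Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach}, Mat. Contemp. 26 (2004).
\bibitem{HS} B. Helffer, J. Sj\"ostrand, \emph{Multiple wells in the semi-classical limit I}, Comm. Partial Differential Equations 9 (1984).
\bibitem{LMS} C. Landim, M. Mariani, I. Seo, \emph{Dirichlet's and Thomson's principles for non-selfadjoint elliptic operators with application to non-reversible metastable diffusion processes}, Arch. Ration. Mech. Anal. 231 (2019).
\bibitem{LS} J. Lee, I. Seo, \emph{Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring--Kramers formula}, Probab. Theory Related Fields 182 (2022).
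\bibitem{LM} D. Le Peutrec, L. Michel, \emph{Sharp spectral asymptotics for nonreversible metastable diffusion processes}, Probab. Math. Phys. 1 (2020).
\bibitem{LMN} D. Le Peutrec, L. Michel, B. Nectoux, \emph{Eyring--Kramers formula for the mean exit time of non-Gibbsian elliptic processes: the non characteristic boundary case}, preprint, 2025.
\bibitem{MS} R. S. Maier, D. L. Stein, \emph{Limiting exit location distributions in the stochastic exit problem}, SIAM J. Appl. Math. 57 (1997).
\bibitem{NK} J. M. Newby, J. P. Keener, \emph{An asymptotic analysis of the spatially inhomogeneous velocity-jump process}, Multiscale Model. Simul. 9 (2011).
\bibitem{P} A. A. Puhalskii, \emph{On large deviations of coupled diffusions with time scale separation}, Ann. Probab. 44 (2016).
\bibitem{Sh} S.-J. Sheu, \emph{Asymptotic behavior of the invariant density of a diffusion Markov process with small diffusion}, SIAM J. Math. Anal. 17 (1986).
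\bibitem{SN} N. A. Sinitsyn, I. Nemenman, \emph{The Berry phase and the pump flux in stochastic chemical kinetics}, Europhys. Lett. 77 (2007).
\bibitem{Sp} K. Spiliopoulos, \emph{Large deviations and importance sampling for systems of slow-fast motion}, Appl. Math. Optim. 67 (2013).
\bibitem{V} A. Yu. Veretennikov, \emph{On large deviations for SDEs with small diffusion and averaging}, Stochastic Process. Appl. 89 (2000).
\end{thebibliography}

\end{document}
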